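\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=0.9in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmD}{\mathrm{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathsf{m}}
\numberwithin{equation}{section}

\title{Synchronization at zero Lyapunov exponent\\ and the rigidity of random limit cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
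\maketitle

\begin{abstract}
A stable limit cycle has one vanishing Lyapunov exponent, and the theory of random isochrons assumes the same spectrum for a stochastic oscillator. What a stochastic differential equation actually does when its top exponent $\lambda_1$ vanishes has been known only for special models or under non-degeneracy conditions on pairs of solutions. We treat this critical case without such conditions. For dissipative equations on $\R^m$ with non-degenerate additive noise, we prove that weak synchronization holds if and only if $\lambda_1\le 0$. For general noise, we show that an equation with $\lambda_1=0$ synchronizes into finitely many clusters unless it preserves a smooth deterministic geometric structure. If the zero exponent is simple, this structure is a foliation carrying a closed one-form, so that phase differences along its leaves are conserved exactly. As a consequence, no equation in our class on the plane has a random limit cycle with this spectrum, and on the annulus we determine exactly which oscillators escape synchronization.
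\end{abstract}

\section{Introduction}

Self-sustained oscillations are usually modelled by limit cycles. A stable limit cycle can be recognized from its Lyapunov spectrum: one exponent vanishes and all others are negative. The vanishing exponent belongs to the phase. Two solutions on the cycle keep their phase difference for all time, and this memory allows one to divide the basin of attraction into isochrons.

With white noise, the model becomes a stochastic differential equation (SDE)
\begin{equation}\label{eq:sde}
\rmd X_t=b(X_t)\,\rmd t+\sum_i\sigma_i(X_t)\circ\rmd W^i_t ,
\end{equation}
whose solutions under a common noise realization form a \emph{random dynamical system} (RDS) $\varphi$, see \cite{Arnold}. Engel and Kuehn \cite{EK} developed a theory of isochrons in this framework. They assume a random cycle whose top Lyapunov exponent $\lambda_1$ is zero and simple, and define isochrons as the stable manifolds of its points. Their explicit examples with this spectrum are all rotationally symmetric. This raises two questions. Which equations have random limit cycles? More generally, what are the dynamics of an SDE with $\lambda_1=0$?

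The neighbouring cases are much better understood. For $\lambda_1<0$, solutions collapse onto finitely many random points \cite{LeJan}; Flandoli, Gess and Scheutzow \cite{FGS} and Newman \cite{Newman} give conditions for a single point. For $\lambda_1>0$, elliptic equations on closed manifolds have random SRB measures \cite{LY}. The closest earlier work on $\lambda_1=0$ is due to Baxendale \cite{Bax91}, building on Baxendale and Stroock \cite{BS}. He proves synchronization in probability on compact manifolds, under non-degeneracy assumptions on the linearized flow and on the motion of pairs of points. Cranston, Gess and Scheutzow \cite{CGS} treat isotropic flows, where the distance between two solutions is a scalar diffusion, and Goverse, Homburg and Lamb \cite{GHL} treat random circle endomorphisms. Rigidity statements without such assumptions are known for circle homeomorphisms \cite{Antonov,Malicet} and when \emph{all} exponents vanish \cite{Bax89}. Neither case contains a dissipative oscillator in dimension two or more.

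We make no non-degeneracy assumption on the linearized flow or on pairs of solutions. Our hypotheses (H1)--(H3), stated in Section~\ref{sec:assumptions}, ask for mixing and accessibility of a single solution and for a moment bound. They hold, for instance, for every elliptic equation on a closed manifold. The following theorem collects the main results.

\begin{thmA}
\leavevmode
\begin{enumerate}
\item Consider $\rmd X_t=b(X_t)\,\rmd t+\sigma\,\rmd W_t$ on $\R^m$, where $\sigma$ is an invertible matrix, $b\in C^2$, $\rmD^2b$ grows at most polynomially, and $\langle b(x),x\rangle\to-\infty$ as $|x|\to\infty$. Then
\[
|\varphi(t,\cdot,x)-\varphi(t,\cdot,y)|\to0\ \text{ in probability for all }x,y
\quad\Longleftrightarrow\quad \lambda_1\le0 .
\]
\item Let \eqref{eq:sde} satisfy {\rm(H1)--(H3)} and $\lambda_1=0$, and suppose that it does not synchronize into finitely many clusters. Then $b$ and all $\sigma_i$ preserve a smooth Riemannian metric or a smooth field of finitely many proper nonzero subspaces. If $\lambda_1$ is simple, they preserve a smooth foliation together with a nowhere vanishing closed one-form on its leaves, defined up to sign.
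\item Let \eqref{eq:sde} satisfy {\rm(H1)--(H3)} and generate a global RDS for which $\lambda_1=0$ is simple. On the plane, it always synchronizes into finitely many clusters. On the annulus, it fails to do so if and only if it has a nowhere vanishing infinitesimal symmetry or an angular coordinate $\vartheta$ with $\rmd\vartheta(X_t)=c_0\,\rmd t+\sum_ic_i\,\rmd W^i_t$ for constants $c_0,c_i$.
\end{enumerate}
\end{thmA}

Thus additive noise leaves no regime between synchronization and a positive exponent. With multiplicative noise, the regime of \cite{EK} does occur, but only in the presence of an exact deterministic structure.

The proof rests on a dichotomy for the linearized flow. In one case its logarithmic norm behaves like a Brownian motion. Nearby solutions then need an infinite expected time to separate, and this forces synchronization; the null recurrence mechanism goes back to \cite{BS,Bax91}. In the other case, the top Oseledets space carries an invariant length which is determined by the past of the noise and also by its future. Independence of past and future then produces a deterministic object. The linear arguments adapt ideas of Furstenberg \cite{Furstenberg}, Furstenberg and Kifer \cite{FK,Kifer}, Guivarc'h and Raugi \cite{GR}, Ledrappier \cite{Ledrappier} and Gordin \cite{Gordin}. For independent matrices, central limit theorems of this type are proved in \cite{BQ} and, with a simple top exponent and no irreducibility, in \cite{BM}.

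Section~\ref{sec:det} recalls the deterministic situation and introduces the guiding examples. Section~\ref{sec:rds} sets up the framework, and Section~\ref{sec:linear} proves the linear dichotomy. The three parts of Theorem~A are proved in Section~\ref{sec:main}, as Theorems~\ref{thm:additive}, \ref{thm:rigid} and~\ref{thm:surface}. After a short conclusion, an appendix contains a moment inequality and the statements of the main external tools.

\section{The deterministic case}\label{sec:det}

Let $x'=b(x)$ be a smooth equation on a closed manifold. If an ergodic invariant measure has a simple top exponent equal to zero, then it is carried by an equilibrium or by a stable hyperbolic limit cycle \cite{ER}. On the basin of such a cycle the flow preserves two objects. One is the vector field $b$, whose flow shifts the phase. The other is the closed one-form $\rmd\xi$, where $\xi$ is the isochron map; it measures phase differences. Noise may respect either of these features, or neither.

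\begin{ex}\label{ex:basic}
(a) The main example of \cite{EK}, in polar coordinates on the punctured plane, is
\[
\rmd\vartheta=h(r)\,\rmd t+\tilde h(r)\circ\rmd W^2_t,\qquad \rmd r=(r-r^3)\,\rmd t+\sigma r\circ\rmd W^1_t .
\]
The field $\partial_\vartheta$ commutes with all coefficients, so rotated solutions remain rotated.

(b) An equation of the form
\[
\rmd\vartheta=c_0\,\rmd t+c_1\,\rmd W^1_t,\qquad \rmd r=f(\vartheta,r)\,\rmd t+g(\vartheta,r)\circ\rmd W^2_t
\]
need not have a symmetry, but it preserves the form $\rmd\vartheta$.

(c) The Hopf normal form with additive noise and shear $\beta$ is
\[
\rmd z=\big((1+\mathrm i)z-(1+\mathrm i\beta)|z|^2z\big)\,\rmd t+\sigma\,\rmd W_t,\qquad z\in\mathbb C .
\]
Its top exponent is negative for small shear \cite{DELR}, and it can be positive for large shear \cite{CE,Bax24}. Part~1 of Theorem~A applies for every $\beta$ and every $\sigma>0$.
\end{ex}

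We will see that (a) and (b) show the only two ways in which an oscillator on the annulus can keep a memory of its phase.

\section{Stochastic oscillators as random dynamical systems}\label{sec:rds}

\subsection{Standing assumptions}\label{sec:assumptions}

Let $M$ be a connected complete Riemannian manifold of dimension $m$. Let $b$ and the finitely many $\sigma_i$ be smooth vector fields, and assume that the solution of \eqref{eq:sde} from each fixed point almost surely does not explode. Over the two-sided Wiener space $(\Omega,\mathbb P)$ with shifts $\theta_t$, the equation generates a local RDS: each $\varphi(t,\omega,\cdot)$, $t\ge0$, is a diffeomorphism between open subsets of $M$. The RDS is \emph{global} if these maps are defined on all of $M$. We need this only in Section~\ref{sec:surface}.

Write $P_t$ for the transition kernels. A random variable \emph{has all moments} if it lies in $L^p$ for every $p<\infty$. Our hypotheses are the following.

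\begin{itemize}
\item[(H1)] There is a stationary probability measure $\rho$ with $\|P_t(x,\cdot)-\rho\|_{\rm TV}\to0$ for every $x$, and $\int\|P_t(x,\cdot)-\rho\|_{\rm TV}\,\rho(\rmd x)=O(t^{-p})$ for every $p$.
\item[(H2)] There is a function $L(\omega,x)\in[0,\infty]$ of $x$ and of the noise on $[0,1]$, with all moments under $\mathbb P\times\rho$, such that the following holds whenever $L<\infty$. First, $\|\rmD\varphi(t,\omega,x)^{\pm1}\|\le e^L$ for $t\le1$. Second, for $|v|\le e^{-L}$ there is $v'$ with
\[
\varphi(1,\omega,\exp_xv)=\exp_{\varphi(1,\omega,x)}v',\qquad |v'-\rmD\varphi(1,\omega,x)v|\le e^L|v|^2 .
\]
\item[(H3)] The measure $\rho$ is equivalent to volume, and the Lie algebra generated by $b$ and the $\sigma_i$ spans every tangent space.
\end{itemize}

We assume (H1) and (H2) throughout. All three hypotheses are standard when $M$ is closed and the $\sigma_i$ span every tangent space. They also hold for the equation
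\begin{equation}\label{eq:additive}
\rmd X_t=b(X_t)\,\rmd t+\sigma\,\rmd W_t\quad\text{on }\R^m ,
\end{equation}
for which we always make the assumptions of Theorem~A, part~1. In particular, we require only $b\in C^2$ in this case.

\begin{lem}
Equation \eqref{eq:additive} satisfies {\rm(H1)--(H3)}.
\end{lem}

\begin{proof}
Let $\mathcal L$ be the generator and $U_p=(1+|x|^2)^p$. Since $\langle b(x),x\rangle\to-\infty$, we have $\mathcal LU_p\le C_p-U_{p-1}$ for every $p\ge1$. Hence there is no explosion, and there is a stationary measure $\rho$ with all moments. By ellipticity the kernels are strong Feller and equivalent to Lebesgue measure, and compact sets are small. This gives (H3). The subgeometric drift criterion of \cite{DFG} gives $\|P_t(x,\cdot)-\rho\|_{\rm TV}\le C_p'U_p(x)\,t^{1-p}$, and hence (H1).

Let $J$ be the supremum of $1+\|\rmD b\|+\|\rmD^2b\|$ over the $1$-neighbourhood of the path $(X_t)_{t\le1}$. It has all moments, by It\^o's formula for $|X_t|^2$ and the Burkholder--Davis--Gundy inequality. Gronwall's inequality gives (H2) with $L=4J$.
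\end{proof}

\subsection{Sample measures, synchronization and random limit cycles}

The \emph{sample measures} $\mu_\omega=\lim_{n\to\infty}\varphi(n,\theta_{-n}\omega,\cdot)\rho$ exist almost surely and depend only on the past of the noise. They satisfy $\varphi(t,\omega,\cdot)\mu_\omega=\mu_{\theta_t\omega}$ and $\mathbb E\mu_\omega=\rho$. Consequently,
\[
\mu^{(2)}=\mathbb E[\mu_\omega\otimes\mu_\omega]
\]
is stationary for the \emph{two-point motion} $(X_t,Y_t)=(\varphi(t,\omega,x),\varphi(t,\omega,y))$.

\begin{prop}[{\cite{LeJan}, \cite[Lemma 2.19 and Proposition 2.20]{FGS}}]\label{prop:lejan}
Either $\mu_\omega$ almost surely has no atoms, or there is $k$ such that $\mu_\omega$ is almost surely uniform on $k$ points. In the second case, $\dist(\varphi(t,\omega,x),\supp\mu_{\theta_t\omega})\to0$ in probability for every $x\in M$.
\end{prop}

In the second case we say that the RDS \emph{synchronizes} (into $k$ clusters). The case $k=1$ is \emph{weak synchronization}. It is equivalent to $\dist(X_t,Y_t)\to0$ in probability for all $x,y$, see \cite{CGS}. If there are $k$ clusters, then any initial points $x_0,\dots,x_k$ satisfy
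\begin{equation}\label{eq:pigeon}
\min_{i\ne j}\dist\big(\varphi(t,\omega,x_i),\varphi(t,\omega,x_j)\big)\to0\quad\text{in probability.}
\end{equation}
The same then holds for random initial points that are independent of the future noise.

\begin{defn}\label{def:cycle}
A \emph{random limit cycle} is an invariant attracting family of closed curves $\mathcal C(\omega)$, measurable with respect to the past of the noise, such that $\inf_{t\ge0}\dist(\varphi(t,\omega,x),\varphi(t,\omega,y))>0$ for all distinct $x,y\in\mathcal C(\omega)$.
\end{defn}

The last condition says that points of the cycle keep distinct phases. It is the property used in the proof of \cite[Theorem 4.3]{EK} to show that their isochrons are disjoint. By \eqref{eq:pigeon}, a synchronizing RDS has no random limit cycle.

\subsection{Past and future}

We work on $\Omega\times M$ with the probability measure $\bP=\mu_\omega(\rmd x)\,\mathbb P(\rmd\omega)$. We write $\bE$ for its expectation, and $\bP_x,\bE_x$ when conditioning on $X_0=x$. The skew product $\Theta_t(\omega,x)=(\theta_t\omega,\varphi(t,\omega,x))$ preserves $\bP$, and it is invertible modulo null sets because $\varphi$ is injective. The map $T=\Theta_1$ is the natural extension of the one-sided skew product over an ergodic Markov chain, so it is ergodic \cite{Kifer}.

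Let $\cF^-$ be generated by $X_0$ and the noise before time $0$, and let $\cF^+$ be generated by $X_0$ and the noise after time $0$. The noise after time $0$ is independent of $\cF^-$. In particular, \emph{$\cF^-$ and $\cF^+$ are conditionally independent given $X_0$}. By injectivity, $\cF^-_n:=T^{-n}\cF^-$ is generated by $X_0$ and the noise before time $n$, for $n\ge0$. All $\sigma$-algebras are completed, and we use measurable selection without further comment.

\section{Linear cocycles with vanishing top exponent}\label{sec:linear}

A \emph{cocycle} will mean a measurable Euclidean vector bundle $V$ over $M$ together with invertible linear maps $A_t\colon V_{X_0}\to V_{X_t}$ such that:
\begin{itemize}
\item $A_{t+s}=(A_t\circ\Theta_s)A_s$, and $A_t$ depends only on $X_0$ and the noise on $[0,t]$;
\item $\|A_t^{\pm1}\|\le e^L$ for $t\le1$, where $L$ is a function of $X_0$ and of the noise on $[0,1]$ with all moments.
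\end{itemize}
The basic example is $\rmD\varphi$. For integers $i\le j$ we write $A_{i,j}=A_{j-i}\circ T^i$, and we put $L_k=L\circ T^{k-1}$.

A random object $\tau$ attached to $V_{X_0}$ is \emph{invariant} if $A_t\tau=\tau\circ\Theta_t$ almost surely for each real $t\ge0$. It is \emph{deterministic} if it depends only on $X_0$. Restrictions to deterministic invariant subbundles, quotients by them, duals and tensor powers are again cocycles. A cocycle is \emph{strongly irreducible} if it has no deterministic invariant finite family of proper nonzero subspaces.

Let $\lambda$ be the top exponent of $A$ and $d$ its multiplicity. The multiplicative ergodic theorem gives an invariant splitting $V=E\oplus E^s$, where $E$ is the Oseledets space of $\lambda$ and $E^s$ is the sum of the slower ones. The space $E$ is $\cF^-$-measurable, and $E^s$ is $\cF^+$-measurable.

\begin{defn}
The cocycle is \emph{diffusive} if there are $\varsigma>0$ and random variables $S_0=0,S_1,S_2,\dots$ with two properties. The linear interpolation of $k/n\mapsto S_k/\sqrt n$ converges in law on $[0,1]$ to $\varsigma B$, where $B$ is a standard Brownian motion. Moreover,
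\begin{equation}\label{eq:diffusive}
\frac1{\sqrt n}\max_{0\le i\le j\le n}\big(\log\|A_{i,j}\|-S_j+S_i\big)\to0\quad\text{in probability.}
\end{equation}
\end{defn}

\subsection{Deterministic subbundles and uniform growth}

\begin{lem}\label{lem:hull}
Let $U$ be an invariant linear or affine subspace that is measurable with respect to $\cF^-$ or to $\cF^+$. Then the smallest linear, respectively affine, subspace $U_x$ that contains $U$ $\bP_x$-almost surely is invariant. For linear $U$, so is the largest subspace that is $\bP_x$-almost surely contained in $U$.
\end{lem}

\begin{proof}
Condition on $X_0$ and the noise on $[0,t]$. In the case of $\cF^-$, the conditional law of $U$ is its law under $\bP_{X_0}$. Since $A_tU\subset U_{X_t}$, we get $A_tU_{X_0}\subset U_{X_t}$. In the case of $\cF^+$, the conditional law of $U\circ\Theta_t$ is the law of $U$ under $\bP_{X_t}$, and we get $A_t^{-1}U_{X_t}\subset U_{X_0}$. The dimensions of $U_{X_0}$ and $U_{X_t}$ have the same distribution, so equality holds in both cases. The last claim follows by passing to annihilators.
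\end{proof}

We denote by $V^s_x$ the largest subspace that is $\bP_x$-almost surely contained in $E^s$. It is a deterministic invariant subbundle. The next lemma is a form of the Furstenberg--Kifer theorem \cite{FK,Kifer}.

\begin{lem}\label{lem:growth}
Suppose $V^s=0$, and let $h_n(x)=\inf_{|v|=1}\bE_x\log|A_nv|$. Then $\int(\lambda-h_n/n)^+\,\rmd\rho\to0$.
\end{lem}

\begin{proof}
Put $p(x,v)=\bP_x(v\in E^s)$. This function is upper semicontinuous in $v$. Hence its supremum $s(x)$ over the unit sphere is attained, and $s(x)<1$ because $V^s_x=0$. Fix a typical $x$ and any $v\neq0$. By the Markov property and L\'evy's zero--one law,
\[
p(X_n,A_nv)\to\mathbf 1_{\{v\in E^s\}}\qquad\bP_x\text{-almost surely.}
\]
For small $\delta>0$, the chain visits $\{s\le1-\delta\}$ infinitely often. So the limit is never $1$, and $p(x,v)=0$. Dini's theorem for upper semicontinuous functions now gives
\[
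\sup_{|v|=1}\bP_x\big(\dist(v,E^s)\le\delta\big)\to0\qquad(\delta\to0).
\]

All exponents on $V/E^s$ equal $\lambda$. Therefore $|A_nv|\ge e^{n(\lambda-o(1))}\dist(v,E^s)$ almost surely, with $o(1)$ independent of $v$. It follows that
\[
p_n(x):=\sup_{|v|=1}\bP_x\big(\log|A_nv|\le n(\lambda-\eps)\big)\to0
\]
for every $\eps>0$ and almost every $x$. Since $\log|A_nv|\ge-L_1-\dots-L_n$, the Cauchy--Schwarz inequality bounds the integral in the statement by $\eps+(|\lambda|+\|L\|_2)(\int p_n\,\rmd\rho)^{1/2}$.
\end{proof}

\subsection{A simple zero exponent}

The projection identifies $E$ with $V/E^s$. We call a structure on this space, such as a norm or a measure on its lines, \emph{two-sided} if it is $\cF^-$-measurable as a structure on $E$ and $\cF^+$-measurable as a structure on $V/E^s$.

\begin{prop}\label{prop:simple}
Let $\lambda=0$ and $d=1$. Then $A$ is diffusive, or $E$ carries a two-sided invariant norm.
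\end{prop}

\begin{proof}
Let $\bar A$ be the cocycle on $\bar V=V/V^s$. Let $\bar e$ be an $\cF^-$-measurable unit vector spanning the image of $E$ in $\bar V$, and put
\[
S_n=\log|\bar A_n\bar e|=\sum_{k<n}S_1\circ T^k .
\]
Then $S_n$ is $\cF^-_n$-measurable, $|S_1|\le L$ and $\bE S_1=0$.

\emph{Step 1: comparison of $A$ with $S$.} Lemma~\ref{lem:growth} applies to $\bar A$, and with its functions $h_N$ we have
\[
\bE[S_{(k+1)N}-S_{kN}\mid\cF^-_{kN}]\ge h_N(X_{kN}).
\]
Given $\eps>0$, choose $N$ with $\int h_N\,\rmd\rho>-\eps N/2$. Apply Lemma~\ref{lem:moments}(b) to $\xi_{k+1}=S_{kN}-S_{(k+1)N}-\eps N/2$, and use \eqref{eq:max} for the intermediate times. This shows that $\sup_n(-S_n-\eps n)$ has all moments.

Take orthonormal frames adapted to the invariant flag $V^s\subset V^s\oplus E\subset V$. In these frames $A_n$ is block upper triangular, with diagonal blocks $A'_n$, $\pm e^{S_n}$ and $A''_n$; blocks of size zero are omitted. Here $A'_n=A_n|_{V^s}$, and $\|A''_n\|\le\|\Lambda^2\bar A_n\|e^{-S_n}$. The cocycles $A'$ and $\Lambda^2\bar A$ have negative top exponents. By Lemma~\ref{lem:moments}(c) and the lower bound on $S_n$, there are $a>0$ and a variable $R\ge0$ with all moments such that
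\begin{equation}\label{eq:dominated}
\|A'_n\|+\|A''_n\|\le e^{R+S_n-an}\qquad(n\ge0).
\end{equation}

For $i\le j\le n$, expand $A_{i,j}$ as a product of one-step triangular matrices. There are at most $(n+3)^2$ terms. Each consists of at most three runs of diagonal blocks, separated by at most two off-diagonal blocks. By \eqref{eq:dominated}, a run from time $k$ to time $k'$ has norm at most $\exp(R\circ T^k+S_{k'}-S_k)$. An off-diagonal block at step $k$ has norm at most $\exp(2L_k+S_k-S_{k-1})$. Thus
\[
\log\|A_{i,j}\|-S_j+S_i\le2\log(n+3)+3\max_{k\le n}R\circ T^k+4\max_{k\le n}L_k ,
\]
and \eqref{eq:diffusive} follows from \eqref{eq:max}.

\emph{Step 2: the angle between $E$ and $E^s$.} Let $\ell$ be the covector on $\bar V$ with kernel $E^s/V^s$ and $\ell(\bar e)=1$. Put $u=\log|\ell|\ge0$. We claim that $u$ has all moments.

Divide the first row of $\bar A_n$ by its first entry $\pm e^{S_n}$. The result is
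\[
\Big(1,\ \sum_{k<n}\pm e^{-S_{k+1}}\beta_{k+1}A''_k\Big),
\]
where $\beta_{k+1}$ is the off-diagonal block of $\bar A_{k,k+1}$. The series converges by \eqref{eq:dominated}. The limit annihilates $E^s/V^s$, because vectors in that space decay exponentially while $S_n=o(n)$. So the limit is $\ell$, and
\[
|\ell|\le1+\sum_{k\ge0}e^{2L_{k+1}+R-ak}.
\]
The claim follows from \eqref{eq:max}.

\emph{Step 3: martingale approximation.} The unit covector $\ell_0=\ell/|\ell|$ is $\cF^+$-measurable up to sign. Hence $f=\log|(\ell_0\circ T)\bar A_1|$ is $\cF^+$-measurable. From $(\ell\circ T)\bar A_1=\pm e^{S_1}\ell$ we get
\begin{equation}\label{eq:pastfuture}
S_1=f+u\circ T-u .
\end{equation}
The function $h(x)=\bE_xf$ has mean zero and all moments, and $\bE[f\mid\cF^-]=h(X_0)$. By Lemma~\ref{lem:moments}(a), $h=g-P_1g$ for some $g$ with all moments. Put
\[
w=\bE[u\mid\cF^-]-g(X_0),\qquad D=S_1-w\circ T+w .
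\]
Then $D$ is $\cF^-_1$-measurable and square integrable. Since $\bE[u\mid\cF^-]\circ T=\bE[u\circ T\mid\cF^-_1]$, equation \eqref{eq:pastfuture} gives
\[
\bE[D\mid\cF^-]=(h+P_1g-g)(X_0)=0 .
\]
So $S_n-w\circ T^n+w$ is a martingale with stationary ergodic increments. If $\varsigma^2:=\bE D^2>0$, then Theorem~\ref{thm:fclt} and \eqref{eq:max} show that $A$ is diffusive.

\emph{Step 4: zero variance.} Suppose $D=0$, so that $S_1=w\circ T-w$. Give $E$ the norm in which the vector projecting to $e^w\bar e$ has length one. This norm is $\cF^-$-measurable and is preserved by $A_1$.

On $V/E^s$, the same norm is $v\mapsto e^{u-w}|\ell_0(v)|$. By \eqref{eq:pastfuture}, the function $w^*=w-u$ satisfies $f=w^*\circ T-w^*$. Birkhoff's theorem gives
\[
w^*=\bE w^*-\lim_{n\to\infty}\frac1n\sum_{k=1}^n\sum_{i<k}f\circ T^i .
\]
Hence $w^*$ is $\cF^+$-measurable, and the norm is two-sided.

Finally, for real $t$, the map $A_t$ multiplies this norm by a factor $c_t$. The factor is $T$-invariant and therefore constant. Moreover, $\log c_t=\bE\log|\bar A_t\bar e|$ is additive in $t$, bounded on $[0,1]$, and zero at $t=1$. So $c_t=1$ for all $t$.
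\end{proof}

\subsection{Higher multiplicity and the dichotomy}

For independent matrices, Guivarc'h and Raugi \cite{GR} showed that strong irreducibility forces the $d$ largest singular values to be comparable; see \cite{Bougerol} for Markov products. We need a version in our measurable setting.

\begin{lem}\label{lem:conformal}
Let $A$ be strongly irreducible. Then $E$ carries a two-sided invariant conformal structure, and there is a measurable function $c>0$ on $M$ such that
\begin{equation}\label{eq:conformal}
c(X_0)\,c(X_n)\,\|A_n\|^d\le\|\Lambda^dA_n\|\qquad\text{almost surely, for all }n\ge0.
\end{equation}
\end{lem}

\begin{proof}
The random probability measures on the projective space of $E$ form a compact convex set. By the Markov--Kakutani theorem, one of them, $\m$, is invariant. All exponents on $E\cong V/E^s$ are equal. Apply Theorem~\ref{thm:ledrappier} to $(T,\cF^+)$ on $V/E^s$ and to $(T^{-1},\cF^-)$ on $E$. This shows that $\m$ is two-sided.

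We claim that $\m$ gives no mass to proper subspaces of $E$. Regard $\m$ as a measure on the lines of $V$, and put $\kappa_x=\bE_x\m$. Invariance and $\cF^-$-measurability give
\[
\kappa_{X_t}=\bE[A_t\kappa_{X_0}\mid X_t].
\]
If the claim fails, then $\cF^+$-measurability on $V/E^s$ provides an $\cF^+$-measurable proper subspace $U\subset V$ with $\bE\,\m(U)>0$. By conditional independence, $\bE\,\kappa_{X_0}(U)>0$.

We now use an argument of Furstenberg \cite{Furstenberg}. Let $k<\dim V$ be the least dimension of a subspace charged by $\kappa_x$ for a set of $x$ of positive measure. Let $a(x)$ be the largest $\kappa_x$-mass of a $k$-dimensional subspace. Distinct such subspaces meet in null sets, so when $a(x)>0$ the maximizers form a finite family $\mathcal U_x$. For a measurable choice of $U'\in\mathcal U_{X_t}$,
\[
a(X_t)=\bE[\kappa_{X_0}(A_t^{-1}U')\mid X_t]\le\bE[a(X_0)\mid X_t].
\]
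The outer inequality is trivial where $a(X_t)=0$. Since $a(X_0)$ and $a(X_t)$ have the same law, equality holds, and comparing second moments gives $a(X_t)=a(X_0)$. Thus $a$ is a positive constant, and $A_t^{-1}U'\in\mathcal U_{X_0}$. The two families have equally distributed cardinalities, so $\mathcal U$ is invariant. This contradicts strong irreducibility and proves the claim.

By Theorem~\ref{thm:tyler}, $\m$ determines a two-sided invariant conformal structure. We represent it by positive semidefinite matrices $q^\pm$ of trace one, measurable with respect to $\cF^\pm$. The matrix $(q^-)^{1/2}$ maps the unit ball of $V$ onto a round ball of $E$, and $v\mapsto|(q^+)^{1/2}v|$ is a round norm on $V/E^s$. By invariance, $(q^+\circ T^n)^{1/2}A_n(q^-)^{1/2}$ has rank $d$, and its nonzero singular values are equal. Since $\|q^\pm\|\le1$,
\[
\tr\big((q^+\circ T^n)\,A_n\,q^-A_n^{\top}\big)\le d\,\|\Lambda^dA_n\|^{2/d}.
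\]

Condition on $X_0$ and the noise on $[0,n]$. Then $q^-$ and $q^+\circ T^n$ are independent, with means $\bar q^-(X_0)$ and $\bar q^+(X_n)$, where $\bar q^\pm(x)=\bE_xq^\pm$. So the last inequality also holds with these means. By Lemma~\ref{lem:hull}, the range of $\bar q^-$ and the kernel of $\bar q^+$ are invariant. Irreducibility makes both matrices positive definite, and \eqref{eq:conformal} follows.
\end{proof}

\begin{thm}[Linear dichotomy]\label{thm:linear}
Let $\lambda=0$, and suppose that $d=1$ or that $A$ is strongly irreducible. If $A$ is not diffusive, then there are deterministic invariant subbundles $G\subset F$ with $E\subset F$ and $F\cap E^s=G$, and a deterministic invariant inner product on $F/G$. In the strongly irreducible case, $F=V$ and $G=0$.
\end{thm}

\begin{proof}
The cocycle $\Lambda^dA$ has a simple top exponent equal to zero, so Proposition~\ref{prop:simple} applies to it.

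Suppose first that $\Lambda^dA$ is diffusive, with sums $S_n$. We show that $A$ is diffusive with sums $S_n/d$; only $d>1$ needs an argument. With $c$ from Lemma~\ref{lem:conformal}, choose $\delta>0$ such that $\Gamma=\{c\ge\delta\}$ has positive measure. The first entrance time $\tau$ of the chain into $\Gamma$ has all moments, by Lemma~\ref{lem:moments}(b) with $\xi_{k+1}=\rho(\Gamma)/2-\mathbf 1_\Gamma(X_k)$. Cut an interval $[i,j]\subset[0,n]$ at its first and last visits to $\Gamma$. Use \eqref{eq:conformal} on the middle part and the one-step bounds on the rest, or on the whole interval if there is no visit. This gives
\[
d\log\|A_{i,j}\|-\log\|\Lambda^dA_{i,j}\|\le C\Big(1+\max_{k\le n}\tau\circ T^k\Big)\Big(1+\max_{k\le n}L_k\Big),
\]
which is $o(\sqrt n)$ by \eqref{eq:max}.

So, if $A$ is not diffusive, $E$ carries a two-sided invariant volume. Together with the conformal structure, which is trivial for $d=1$, it defines a two-sided invariant inner product. Write this inner product as an $\cF^+$-measurable quadratic form $q$ on $V$ with kernel $E^s$. Let $\mathcal Q_x$ be the smallest affine space of quadratic forms that contains $q$ $\bP_x$-almost surely, and put
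\[
\Sigma_x=\{v\in V_x:\ Q(v)=1\text{ for all }Q\in\mathcal Q_x\},\qquad F_x=\operatorname{span}\Sigma_x,\qquad G_x=F_x\cap V^s_x .
\]
These sets are invariant by Lemma~\ref{lem:hull}. The unit sphere of $E$ is $\cF^-$-measurable, and $q=1$ on it. By conditional independence, it almost surely lies in $\Sigma_{X_0}$. Hence $E\subset F$.

The form $\bE_x[q/(1+\|q\|)]$ has kernel $V^s_x$ and is at most $1$ on $\Sigma_x$. So the image of $\Sigma_x$ in $F_x/G_x$ is bounded. It is also symmetric and spanning. The ellipsoid of least volume containing it defines a deterministic invariant inner product.

The chain returns infinitely often to a set on which this inner product is uniformly comparable to the Euclidean one. Thus no nonzero vector of $F/G$ tends to zero under the cocycle, which gives $F\cap E^s=G$. The last assertion holds because $F\neq0$ and $G\ne V$.
\end{proof}

\section{Synchronization and rigidity}\label{sec:main}

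\subsection{Nearby solutions separate in infinite expected time}

Let $\mathcal D\subset M\times M$ be a Borel set that the two-point motion does not leave, and let $\delta\colon\mathcal D\to[0,\infty)$ be measurable. We say that a cocycle $A$ \emph{linearizes} $\delta$ if, for every starting point $(x,y)\in\mathcal D$, there are almost surely vectors $v_k\in V_{X_k}$ with
\begin{equation}\label{eq:linearize}
|v_0|=\delta(x,y),\qquad\delta(X_k,Y_k)\le|v_k|,\qquad|v_{k+1}-A_{k,k+1}v_k|\le e^{L_{k+1}}|v_k|^2 .
\end{equation}
Here $v_{k+1}$ is required to exist only if $|v_i|\le e^{-L_{i+1}}$ for all $i\le k$. By (H2), $\rmD\varphi$ linearizes the Riemannian distance.

\begin{prop}\label{prop:trap}
Suppose that $A$ linearizes $\delta$, and that $A$ is diffusive or has negative top exponent. Then there are $\eps_0>0$ and a set $\Gamma$ with $\rho(\Gamma)>0$ such that
\[
\nu\{(x,y):\ x\in\Gamma,\ 0<\delta(x,y)\le\eps_0\}=0
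\]
for every stationary probability measure $\nu$ of the two-point motion on $\mathcal D$.
\end{prop}

The idea is that the pair moves from logarithmic depth $N$ to depth $KN$ with probability of order $1/K$, in a time of order $K^2N^2$. The gain in time outweighs the loss in probability.

\begin{proof}
\emph{Step 1: a favourable event.} For integers $K\ge2$ and $N$, let $n=K^2N^2$. Let $\mathcal E_N$ be the event that there are numbers $s_0=0,s_1,\dots,s_n$ such that, for $1\le k\le n$ and $0\le i\le j\le n$,
\[
s_k\le\tfrac N2,\quad s_n\le-2KN,\quad|s_k-s_{k-1}|\le\tfrac N{10},\quad L_k\le\tfrac N{10},\quad\log\|A_{i,j}\|\le s_j-s_i+\tfrac N{10}.
\]
It depends only on $X_0$ and the noise on $[0,n]$. In the diffusive case take $s_k=S_k$. By the reflection principle,
\[
\liminf_{N\to\infty}\bP(\mathcal E_N)\ge p:=\Pr\Big(\max_{[0,1]}\varsigma B\le\tfrac1{2K},\ \varsigma B_1\le-2\Big)=\Pr\big(2\le\varsigma B_1\le2+\tfrac1K\big).
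\]
This is of order $1/K$, so we can fix $K$ with $pK^2>2$. If $\lambda<0$, take $s_k=\lambda k/2$. Then $\bP(\mathcal E_N)\to1$ by Lemma~\ref{lem:moments}(c) and \eqref{eq:max}, and we put $p=1$ and $K=2$.

\emph{Step 2: the nonlinear terms.} Let $N$ be large. We claim that on $\mathcal E_N$, the bound $|v_0|\le e^{-N}$ implies
\begin{equation}\label{eq:bootstrap}
|v_k|\le2e^{s_k-0.9N}\qquad(0\le k\le n).
\end{equation}
Suppose that this holds for all $i<k$. Then $|v_i|\le2e^{-0.4N}\le e^{-L_{i+1}}$, so \eqref{eq:linearize} applies up to time $k$. Since $2s_i-s_{i+1}\le0.6N$,
\[
|v_k|\le\|A_{0,k}\||v_0|+\sum_{i<k}\|A_{i+1,k}\|e^{L_{i+1}}|v_i|^2\le e^{s_k-0.9N}+4n\,e^{s_k-N}.
\]
As $4ne^{-0.1N}\le1$, this proves \eqref{eq:bootstrap}. In particular, $|v_k|\le e^{-N/3}$ for $k\le n$, and $|v_n|\le e^{-2KN}$.

\emph{Step 3: fixed starting points.} By (H1) there are an integer $r$ and a set $\Gamma$ with $\rho(\Gamma)\ge1-p/8$ on which $\|P_r(x,\cdot)-\rho\|_{\rm TV}\le p/8$ and $\bE_x(L_1+\dots+L_r)$ is bounded. For all $N$ beyond some $N_0$ and all $x\in\Gamma$, the event
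\[
\Big\{\sum_{k\le r}(L_k+1)\le N\Big\}\ \cap\ T^{-r}\mathcal E_N\ \cap\ \{X_{r+n}\in\Gamma\}
\]
has $\bP_x$-probability at least $p/2$. Suppose that this event occurs and that $\delta(x,y)\le e^{-2N}$. During the first $r$ steps, \eqref{eq:linearize} gives $|v_{k+1}|\le e^{L_{k+1}+1}|v_k|$, so $|v_k|\le e^{-N}$ for $k\le r$. Step~2 then applies from time $r$. Hence $\delta\le e^{-N/3}$ during all $r+n$ steps, and at the end $X_{r+n}\in\Gamma$ and $\delta\le e^{-2KN}$. We call this a successful stage of order $N$.

\emph{Step 4: iteration.} Put $\eps_0=e^{-2N_0}$, and start from a pair with $x\in\Gamma$ and $\delta\le\eps_0$. Run consecutive stages of orders $N_0,KN_0,K^2N_0,\dots$. The $j$-th stage ends at a deterministic time $t_j\ge K^{2j}$. By the Markov property, the first $j$ stages all succeed with probability at least $(p/2)^j$.

Suppose that $\mathcal B=\{x\in\Gamma,\ \eps\le\delta\le\eps_0\}$ has positive $\nu$-measure for some $\eps>0$. Choose $j_0$ such that $\delta<\eps$ throughout every successful stage after the $j_0$-th. Let $\tau$ be the first integer time after $t_{j_0}$ at which the pair lies in $\mathcal B$. From any starting point in $\mathcal B$, the mean of $\tau$ is at least $(pK^2/2)^j$ for every $j>j_0$, so it is infinite.

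On the other hand, $\tau$ is at most the $(t_{j_0}+1)$-th return time to $\mathcal B$. By Kac's lemma, the mean of that time under $\nu(\cdot\mid\mathcal B)$ is at most $(t_{j_0}+1)/\nu(\mathcal B)$. This is a contradiction.
\end{proof}

\subsection{Regularity of invariant structures}

We say that the SDE \emph{preserves} a smooth structure if the local flows of $b$ and of all $\sigma_i$ preserve it.

\begin{lem}\label{lem:smooth}
Assume {\rm(H3)}. Let $\tau$ be a measurable section of a smooth bundle associated with the frame bundle of $M$, and suppose that $\tau$ is invariant under $\rmD\varphi$. Then $\tau$ agrees almost everywhere with a smooth section that the SDE preserves. For equation \eqref{eq:additive}, this section is constant.
\end{lem}

The lemma applies to fields of finitely many subspaces, and to pairs $G\subset F$ with an inner product on $F/G$.

\begin{proof}
Call a diffeomorphism between open sets a \emph{symmetry} if it maps $\tau$ to $\tau$ almost everywhere. Symmetries are closed under composition and inversion. They are also closed under local $C^1$ convergence to a diffeomorphism: if $\psi_k\to\psi$ in this sense, then $\tau\circ\psi_k\to\tau\circ\psi$ locally in measure, by Lusin's theorem.

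Since $\rho$ is equivalent to volume, almost every $\varphi(t,\omega,\cdot)$ is a symmetry. By Theorem~\ref{thm:support}, the local flow of $b+u\sigma_i$ consists of symmetries for every constant $u$. Taking $u=0$ gives the flow of $b$. Taking time $s/u$ and letting $u\to\infty$ gives the flow of $\sigma_i$. For \eqref{eq:additive} we obtain all translations, so $\tau$ is almost everywhere constant; this uses only $b\in C^2$.

In general, fix $x$. By (H3) and the orbit theorem \cite{Sussmann}, compositions of these local flows act transitively on $M$. Moreover, some push-forwards $Y_1,\dots,Y_m$ of the fields $b,\sigma_i$ by such compositions form a basis of $T_xM$. The maps $\Psi_s=\exp(s_1Y_1)\circ\dots\circ\exp(s_mY_m)$ are symmetries for small $s\in\R^m$. For all $y$ close to $x$, the map $s\mapsto\Psi_s(y)$ is a chart covering $x$. By Fubini's theorem, we can choose such a $y$ with
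\[
\tau(\Psi_s(y))=\rmD\Psi_s(y)\,\tau(y)\qquad\text{for almost every }s.
\]
The right-hand side is smooth in $s$. The resulting local smooth versions agree on overlaps, and by continuity they are invariant everywhere.
\end{proof}

\subsection{Main theorem for additive noise}

For $\lambda_1<0$, results like (i) below are known from \cite{FGS}. For results like (ii), see \cite{LY,Bax91} on compact manifolds and \cite{Vorkastner} for an example on $\R^m$. The essential new case is $\lambda_1=0$, where we allow any multiplicity and any invariant subspaces.

\begin{thm}\label{thm:additive}
Consider equation \eqref{eq:additive}.
\begin{enumerate}
\item[(i)] If $\lambda_1\le0$, then $\mu_\omega$ is almost surely a Dirac measure, so weak synchronization holds.
\item[(ii)] If $\lambda_1>0$, then $\mu_\omega$ almost surely has no atoms.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: reduction to irreducible blocks.} Let $0=V_0\subsetneq V_1\subsetneq\dots\subsetneq V_l=\R^m$ be a maximal chain of subspaces that are invariant under all matrices $\rmD b(x)$. The difference $z_t=Y_t-X_t$ of two solutions satisfies
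\begin{equation}\label{eq:difference}
\dot z_t=\Big(\int_0^1\rmD b(X_t+sz_t)\,\rmd s\Big)z_t .
\end{equation}
Hence $z_t\in V_j$ if and only if $z_0\in V_j$. Let $A^j$ be the cocycle induced by $\rmD\varphi$ on $V_j/V_{j-1}$. Then $\lambda_1$ is the largest of the top exponents of the $A^j$.

Each $A^j$ is strongly irreducible. Indeed, by Lemma~\ref{lem:smooth}, an invariant finite family of subspaces is constant and is preserved by the flow of $b$. By continuity in time, each member is preserved. Each member is then invariant under all $\rmD b(x)$, so it is trivial by maximality of the chain.

On $\mathcal D_j=\{y-x\in V_j\}$, the cocycle $A^j$ linearizes $\delta_j(x,y)=\dist(y-x,V_{j-1})$, with $v_k$ the class of $z_k$ in $V_j/V_{j-1}$. To see this, replace $Y_k$ by $X_k+v$, where $v$ is the shortest representative of $v_k$. By \eqref{eq:difference} this does not change $v_{k+1}$, and (H2) gives \eqref{eq:linearize}.

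\emph{Step 2: the support of every stationary probability measure $\nu$ of the two-point motion contains the diagonal.} By Theorem~\ref{thm:support}, $\supp\nu$ is invariant under the forward flow of $b$, acting on both points. Using large controls as in Lemma~\ref{lem:smooth}, it is also invariant under simultaneous translations. So $\supp\nu=\{y-x\in\Delta\}$ for a closed set $\Delta$.

Let $v\in\Delta$ have minimal length. The flow of $b$ cannot shorten $v$, so $\langle b(x+v)-b(x),v\rangle\ge0$ for all $x$. Summing over $x=kv$ with $-N\le k<N$ gives
\[
\langle b(Nv),Nv\rangle+\langle b(-Nv),-Nv\rangle\ge0\qquad\text{for all }N .
\]
Since $\langle b(x),x\rangle\to-\infty$, this forces $v=0$.

\emph{Step 3: proof of} (i). Suppose that $\mu^{(2)}$ is not concentrated on the diagonal. Then it charges one of the invariant sets $\{y-x\in V_j\setminus V_{j-1}\}$. Let $\nu$ be its normalized restriction to that set. This measure is stationary, and $\delta_j>0$ holds $\nu$-almost surely.

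Assume first that $A^j$ has top exponent zero and is not diffusive. By Theorem~\ref{thm:linear} and Lemma~\ref{lem:smooth}, there is a constant inner product on $V_j/V_{j-1}$ for which every $\rmD b(x)$ induces a skew-symmetric map. By \eqref{eq:difference}, the length of the class of $z_t$ is then constant. Restrict $\nu$ to the pairs for which this length exceeds a small $\eps>0$. This gives a stationary measure supported away from the diagonal, contrary to Step~2.

So $A^j$ is diffusive or has negative top exponent. Proposition~\ref{prop:trap} gives
\[
\nu\{x\in\Gamma,\ \delta_j\le\eps_0\}=0 .
\]
The function $x\mapsto P_1(x,\Gamma)$ is continuous and positive, and $|z_1|\to0$ in probability as $(x,y)\to(0,0)$. Hence the displayed set is reached at time $1$ with positive probability from every pair in $\mathcal D_j$ close to $(0,0)$. Such pairs have positive $\nu$-measure by Step~2. This contradicts stationarity. Therefore $\mu^{(2)}$ is concentrated on the diagonal, and $\mu_\omega$ is a Dirac measure.

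\emph{Step 4: proof of} (ii). Choose $j$ such that $A^j$ has top exponent $\lambda>0$, and suppose that there are $k$ clusters. Take $k+1$ initial points with law $\rho$, independent of the noise, that share their class modulo $V_j$ and are conditionally independent given this class. Since $\rho$ has a density, their differences almost surely lie in $V_j\setminus V_{j-1}$. Let $X_t,Y_t$ be the first two solutions. By \eqref{eq:pigeon} and exchangeability, $s_t=\log\delta_j(X_t,Y_t)$ satisfies
\begin{equation}\label{eq:deep}
\liminf_{t\to\infty}\Pr(s_t\le-2R)\ge\alpha:=\binom{k+1}2^{-1}\qquad\text{for every }R .
\end{equation}
Both solutions are stationary, so \eqref{eq:difference} shows that $\dot s_t$ is bounded in $L^2$.

Lemma~\ref{lem:growth} applies to $A^j$ by irreducibility. Fix $n$ with $\int(\lambda-h_n/n)^+\rmd\rho\le\alpha\lambda/4$. Let $\psi$ be a $C^2$ function with $0\le\psi'\le1$ and $|\psi''|\le2/R$, such that $\psi'=1$ on $(-\infty,-2R]$ and $\psi'=0$ on $[-R,\infty)$.

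Let $t$ be an integer. If $s_t\le-R$ and $L_{t+1}+\dots+L_{t+n}$ is bounded by a fixed constant, then \eqref{eq:linearize} gives
\[
s_{t+n}-s_t=\log\big(|A^j_{t,t+n}v_t|/|v_t|\big)+O(e^{-R}).
\]
Both the increment and the logarithm are bounded in $L^2$, uniformly in $t$. So the mean of their absolute difference on $\{s_t\le-R\}$ tends to zero as $R\to\infty$, uniformly in $t$. Taylor's formula and the Markov property now give
\[
\mathbb E[\psi(s_{t+n})-\psi(s_t)]\ge\mathbb E[\psi'(s_t)h_n(X_t)]-o(1)\ge n\lambda\big(\Pr(s_t\le-2R)-\tfrac\alpha4\big)-o(1),
\]
where $o(1)\to0$ as $R\to\infty$, uniformly in $t$.

Fix a large $R$. By \eqref{eq:deep}, the right-hand side is at least $n\lambda\alpha/2$ for all large $t$. Hence the means of $(\psi(s_{in})-\psi(s_0))/i$ have a positive lower limit as $i\to\infty$. But these variables are bounded in $L^2$, and their upper limit is at most zero because $\psi$ is bounded above. This is impossible, and Proposition~\ref{prop:lejan} completes the proof.
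\end{proof}

\subsection{Main theorem for general noise}

\begin{thm}[Rigidity]\label{thm:rigid}
Assume {\rm(H1)--(H3)} and $\lambda_1\le0$, and suppose that the RDS does not synchronize. Then $\lambda_1=0$, and the following holds.
\begin{enumerate}
\item[(i)] The SDE preserves a smooth Riemannian metric or a smooth field of finitely many proper nonzero subspaces.
\item[(ii)] If $\lambda_1$ is simple, then the SDE preserves a smooth integrable subbundle $F\subset TM$ and a nowhere vanishing one-form $\eta$ on $F$, defined up to sign and closed along the leaves. Moreover, $E\subset F$ and $E^s\cap F=\ker\eta$ almost surely.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that $\rmD\varphi$ is diffusive or that $\lambda_1<0$. Apply Proposition~\ref{prop:trap} to the Riemannian distance and $\nu=\mu^{(2)}$. For $\bP$-almost every $(\omega,x)$ with $x\in\Gamma$, the punctured ball of radius $\eps_0$ around $x$ is $\mu_\omega$-null. Since $x\in\supp\mu_\omega$, the point $x$ is an atom. Then the RDS synchronizes by Proposition~\ref{prop:lejan}, contrary to our assumption.

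Hence $\lambda_1=0$ and $\rmD\varphi$ is not diffusive. If $\rmD\varphi$ is strongly irreducible, Theorem~\ref{thm:linear} gives an invariant measurable metric. Otherwise there is an invariant finite family of subspaces. In both cases Lemma~\ref{lem:smooth} gives (i).

Now let $\lambda_1$ be simple. Theorem~\ref{thm:linear} gives an invariant inner product on a line bundle $F/G$. Write it as $\eta^2$, where $\eta$ is a form on $F$ defined up to sign. By Lemma~\ref{lem:smooth}, the pair $(F,\pm\eta)$ is smooth and is preserved by the SDE and by $\varphi$. We enlarge it until it becomes integrable.

Choose the sign of $\eta$ locally, and let $H_x\subset T_xM\oplus\R$ be the graph of $\eta_x$. For local sections $Y,Y'$ of $F$, put
\[
\mathcal R(Y\wedge Y')=\big([Y,Y'],\ Y\eta(Y')-Y'\eta(Y)\big)\ \bmod H .
\]
This expression is linear over functions, so it defines linear maps $\mathcal R_x\colon\Lambda^2F_x\to(T_xM\oplus\R)/H_x$. They commute with every local diffeomorphism that preserves $(F,\pm\eta)$, acting on $\R$ by the corresponding sign. These diffeomorphisms act transitively by (H3). So $\mathcal R$ has constant rank, and the class of $(0,1)$ lies in its image either everywhere or nowhere.

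Suppose that it lies in the image everywhere, say $[(0,1)]=\mathcal R_x\zeta$. Then
\[
\pm[(0,1)]=\mathcal R_{X_n}\big(\Lambda^2\rmD\varphi(n,\omega,x)\,\zeta\big).
\]
Since the zero exponent is simple, $\Lambda^2\rmD\varphi(n,\omega,x)\to0$ almost surely. Along the return times to a compact set, the right-hand side therefore tends to zero. The left-hand side stays away from zero there, because $H$ is a graph. This is a contradiction.

It follows that the preimage of the image of $\mathcal R$ in $TM\oplus\R$ is again a graph. It is the graph of a form $\eta'$ that extends $\eta$ to $F'=F+[F,F]$. The pair $(F',\pm\eta')$ is smooth and has all the symmetries of $(F,\pm\eta)$. Its rank is larger unless $\mathcal R=0$. After finitely many repetitions we reach a pair with $\mathcal R=0$, which says exactly that $F$ is integrable and that $\eta$ is closed along its leaves.

For the final pair we still have $E\subset F$, so $E^s\cap F$ has codimension one in $F$. The quantity $|\eta(v)|$ is conserved, while vectors in $E^s$ tend to zero. Recurrence to compact sets gives $E^s\cap F\subset\ker\eta$, and equality follows.
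\end{proof}

\begin{remark}
(i) In part (ii), $\eta$ is locally the differential of a function on each leaf. This function is a phase that does not depend on the noise, and the flow conserves its increments along leafwise paths. The spaces $E^s$ are the tangent spaces of the random isochrons of \cite{EK}. Inside a leaf, the directions of the isochrons are therefore deterministic.

(ii) The exceptional structures can be excluded at a single point $x$. Consider the fields in the Lie algebra generated by $b$ and the $\sigma_i$ that vanish at $x$. Their flows preserve every structure that the SDE preserves. If $m\ge2$ and their linearizations at $x$ span a space containing $\mathfrak{sl}(m,\R)$, then neither structure in part (i) exists, and $\lambda_1\le0$ implies synchronization.

(iii) A sphere of even dimension is simply connected, and its tangent bundle has no proper nonzero subbundle. So every elliptic SDE on such a sphere synchronizes, has $\lambda_1>0$, or acts by isometries of some Riemannian metric.
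\end{remark}

\subsection{Oscillators on the plane and on the annulus}\label{sec:surface}

\begin{thm}\label{thm:surface}
Assume {\rm(H1)--(H3)}, that the RDS is global, and that $\lambda_1=0$ is simple.
\begin{enumerate}
\item[(i)] If $M$ is diffeomorphic to $\R^2$, then the RDS synchronizes. In particular, it has no random limit cycle.
\item[(ii)] If $M$ is diffeomorphic to $S^1\times\R$, then the RDS fails to synchronize if and only if one of the following holds:
\begin{enumerate}
\item[(a)] there is a nowhere vanishing vector field $Y$ that commutes with $b$ and all $\sigma_i$;
\item[(b)] there are a submersion $\vartheta\colon M\to\R/2\pi\mathbb Z$ and constants $c_0,c_i$ such that every solution satisfies $\rmd\vartheta(X_t)=c_0\,\rmd t+\sum_ic_i\,\rmd W^i_t$.
\end{enumerate}
In case {\rm(a)}, almost all orbits of $Y$ are closed and have the same period.
\end{enumerate}
\end{thm}

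\begin{proof}
Let $M$ be the plane or the annulus, and suppose that the RDS does not synchronize. Take $(F,\pm\eta)$ from Theorem~\ref{thm:rigid}(ii).

\emph{Rank two.} Here $\eta$ is a closed form, defined up to sign. For $Z\in\{b,\sigma_i\}$, Cartan's formula shows that $|\eta(Z)|$ is constant. These constants do not all vanish, since otherwise the whole Lie algebra would be tangent to $\ker\eta$. Requiring $\eta(Z)>0$ for a suitable $Z$ fixes the sign globally.

If $\eta=\rmd\vartheta$ for a real function $\vartheta$, then $\vartheta(X_t)-\vartheta(X_0)=c_0t+\sum_ic_iW^i_t$ with constants that are not all zero. This family is not tight, which contradicts stationarity. So $\eta$ is not exact, and $M$ is the annulus. Rescaling the period of $\eta$ to $2\pi$ gives (b).

\emph{Rank one.} Let $\tilde M=\{v\in F:|\eta(v)|=1\}$. This double cover of $M$ carries a tautological vector field $Y$, whose local flow we denote by $\Phi_s$. The RDS lifts to $\tilde M$ and preserves $Y$, and the symmetric lift $\tilde\rho$ of $\rho$ is stationary.

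Let $t^+(v)\in(0,\infty]$ be the forward existence time of the $Y$-orbit of $v$. A global RDS maps orbit segments to orbit segments, so $t^+$ does not decrease along solutions. By stationarity, it is almost surely conserved. By ergodicity, the set $\{t^+(v),t^+(-v)\}$ is then almost everywhere constant. Each finite level set of $t^+$ is null, because $t^+$ decreases at unit speed along $Y$. Hence $t^+=\infty$ almost everywhere. Replacing $v$ by $-v$ gives the same conclusion backwards in time.

The measure $\Phi_s\tilde\rho$ is therefore defined and stationary. By (H1) it projects to $\rho$, so $\Phi_s\tilde\rho\le2\tilde\rho$ for all $s\in\R$. Thus $\Phi$ has no wandering set of positive measure, and almost every orbit is recurrent. Each component of $\tilde M$ embeds in the plane, where recurrent orbits are periodic by the Poincar\'e--Bendixson argument.

So almost every leaf of $F$ is closed. A closed leaf cannot bound a disc, because $F$ has no singularities. Hence $M$ is the annulus, and the leaf generates its fundamental group. The bundle $F$ is orientable along this leaf, and therefore on $M$. This gives (a), and it completes the proof of (i). Since $\varphi$ is injective, the minimal period is conserved along solutions, so it is almost everywhere constant.

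\emph{The converse.} Assume (a). Then $Y(X_t)$ solves the variational equation, so $\varphi$ preserves $Y$. The argument above applies on $M$ itself. It gives the assertion on closed orbits, and it gives $\Phi_s\rho=\rho$. For any $k$, let $x$ have law $\rho$ and consider the points $x,\Phi_sx,\dots,\Phi_{ks}x$. Their joint motion is stationary, and for small $s>0$ they are distinct with positive probability. This rules out \eqref{eq:pigeon}.

Assume (b). Then solutions with distinct values of $\vartheta$ keep their phase differences. Their laws are tight by (H1), and $\vartheta$ is uniformly continuous on compact sets. Again \eqref{eq:pigeon} fails for every $k$.
\end{proof}

Cases (a) and (b) are coordinate-free versions of Example~\ref{ex:basic}(a) and (b). In case (b), the generator satisfies $\mathcal L\vartheta=c_0$ and has the eigenfunction $e^{\mathrm i\vartheta}$. So $\vartheta$ also solves the equations that underlie the mean return time phase \cite{SP,CLT} and the eigenfunction phase \cite{TL}.

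\section{Conclusion}

For a deterministic flow, a simple zero top exponent away from equilibria signals a limit cycle. Under (H1)--(H3), the same spectrum leads to synchronization, unless the equation preserves a phase form exactly. The random limit cycles on which the theory of \cite{EK} is built thus belong to a rigid class of equations, which we have determined on the plane and on the annulus. For additive noise the class is empty in every dimension, and the sign of $\lambda_1$ alone decides whether weak synchronization occurs.

Our results concern convergence of points in probability, and make no claim about the contraction of whole sets. They also allow invariant random circles on which the dynamics synchronizes. On general manifolds, the structure in Theorem~\ref{thm:rigid} is necessary for the failure of synchronization, but we have not shown that it is sufficient. Describing the sample measures within this rigid class remains open.

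\appendix
\section{Auxiliary results}

\subsection{A moment inequality}

If $\xi$ has all moments, then a union bound and the Borel--Cantelli lemma show that, for every $\eps>0$,
\begin{equation}\label{eq:max}
\sup_{k\ge0}\big(|\xi\circ T^k|-\eps k\big)\ \text{ has all moments},\qquad\max_{k\le n}|\xi\circ T^k|=o(n^\eps)\ \text{ almost surely.}
\end{equation}

\begin{lem}\label{lem:moments}
Let $N\ge1$ be an integer, and let $h$ be a function on $M$ with all moments under $\rho$.
\begin{enumerate}
\item[(a)] There is a function $g$ with all moments such that $g-P_Ng=h-\int h\,\rmd\rho$.
\item[(b)] Let $\xi_k$ be $\cF^-_{kN}$-measurable, with $\sup_k\|\xi_k\|_p<\infty$ for every $p$. If $\bE[\xi_{k+1}\mid\cF^-_{kN}]\le h(X_{kN})$ and $\int h\,\rmd\rho<0$, then $\sup_{k\ge0}(\xi_1+\dots+\xi_k)$ has all moments.
\item[(c)] If a cocycle has top exponent $\lambda<\lambda'$, then $\sup_{n\ge0}(\log\|A_n\|-\lambda'n)$ has all moments.
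\end{enumerate}
\end{lem}

\begin{proof}
(a) The operator $h\mapsto P_th-\int h\,\rmd\rho$ has norm at most $2$ on each $L^q(\rho)$. By (H1), its norm from $L^\infty$ to $L^1$ decays faster than any power of $t$. By interpolation, the series $g=\sum_{k\ge0}(P_{kN}h-\int h\,\rmd\rho)$ converges in every $L^p$ with $p<\infty$.

(b) Put $a=-\int h\,\rmd\rho$. By (a),
\[
\xi_1+\dots+\xi_k\le-ak+M_k+g(X_0)-g(X_{kN}),
\]
where $M_k$ is a martingale whose increments are bounded in every $L^p$. Burkholder's inequality gives $\|M_k\|_p\le C_p\sqrt k$. So the sum exceeds $y\ge1$ with probability at most $C'_pk^{p/2}(y+ak)^{-p}$. Summing over $k$ gives $O(y^{1-p/2})$ for every $p>2$.

(c) Choose $\lambda''\in(\lambda,\lambda')$ and $N$ with $\bE\log\|A_N\|<\lambda''N$. Apply (b) to $\xi_k=\log\|A_{(k-1)N,kN}\|-\lambda''N$ with $h(x)=\bE_x\xi_1$. Then use submultiplicativity of the norm, and \eqref{eq:max} for the intermediate times.
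\end{proof}

\subsection{Results from the literature}

\begin{thm}[Invariance principle \cite{Ledrappier}; see also \cite{AV}]\label{thm:ledrappier}
Let $T$ be an invertible measure-preserving map of a Lebesgue probability space. Let $\mathcal G$ be a $\sigma$-algebra with $T^{-1}\mathcal G\subset\mathcal G$ whose iterates generate the full $\sigma$-algebra. Let $A$ be a $\mathcal G$-measurable function with values in $\mathrm{GL}(d,\R)$, with $\log\|A^{\pm1}\|$ integrable, and with all Lyapunov exponents equal. Then every measurable family $\m$ of probability measures on projective space with $A\m=\m\circ T$ is $\mathcal G$-measurable modulo null sets.
\end{thm}

\begin{thm}[{\cite[Section 18]{Billingsley}}]\label{thm:fclt}
Let $M_k$ be a martingale with $M_0=0$ and stationary ergodic increments of variance $\varsigma^2\in(0,\infty)$. Then the linear interpolation of $k/n\mapsto M_k/\sqrt n$ converges in law in $C[0,1]$ to $\varsigma B$.
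\end{thm}

\begin{thm}[\cite{Tyler}]\label{thm:tyler}
Let $\m$ be a probability measure on the lines of $\R^d$ that gives no mass to proper subspaces. Then $Q\mapsto\int\log(Q(v)/|v|^2)\,\m(\rmd v)$ has a unique minimizer among positive definite forms of determinant one. Its conformal class depends measurably and $\mathrm{GL}(d,\R)$-equivariantly on $\m$.
\end{thm}

\begin{thm}[{Support theorem for flows \cite[Section 5.7]{Kunita}}]\label{thm:support}
Let $u_i$ be constants, and suppose that the flow of $b+\sum_iu_i\sigma_i$ exists up to time $t$ on the closure of a relatively compact open set $O$. Then, for every $\eps>0$, with positive probability $\varphi(t,\omega,\cdot)$ is defined on $O$ and is $\eps$-close in $C^1(O)$ to the time-$t$ map of this flow.
\end{thm}

This local form follows by cutting off the vector fields outside a neighbourhood of the controlled trajectories. For \eqref{eq:additive} with $b\in C^2$, it follows directly from the continuous dependence of the solution and of its derivative on $\omega$.

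\begin{thebibliography}{99}\small

\bibitem{Antonov} V.~A. Antonov. Modeling of processes of cyclic evolution type. Synchronization by a random signal. \emph{Vestnik Leningrad. Univ. Mat. Mekh. Astronom.}, no.~2, 1984.

\bibitem{Arnold} L.~Arnold. \emph{Random Dynamical Systems}. Springer, 1998.

\bibitem{AV} A.~Avila and M.~Viana. Extremal Lyapunov exponents: an invariance principle and applications. \emph{Invent. Math.} 181, 2010.

\bibitem{BM} P.~G. Barrientos and D.~Malicet. Limit theorems for random matrix products with a simple top Lyapunov exponent. arXiv:2610.12678, 2026.

\bibitem{Bax89} P.~H. Baxendale. Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms. \emph{Probab. Theory Related Fields} 81, 1989.

\bibitem{Bax91} P.~H. Baxendale. Statistical equilibrium and two-point motion for a stochastic flow of diffeomorphisms. In \emph{Spatial Stochastic Processes}, Birkh\"auser, 1991.

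\bibitem{Bax24} P.~H. Baxendale. Lyapunov exponents and shear-induced chaos for a Hopf bifurcation with additive noise. \emph{Probab. Theory Related Fields}, 2024.

\bibitem{BS} P.~H. Baxendale and D.~W. Stroock. Large deviations and stochastic flows of diffeomorphisms. \emph{Probab. Theory Related Fields} 80, 1988.

\bibitem{BQ} Y.~Benoist and J.-F. Quint. Central limit theorem for linear groups. \emph{Ann. Probab.} 44, 2016.

\bibitem{Billingsley} P.~Billingsley. \emph{Convergence of Probability Measures}, 2nd edition. Wiley, 1999.

\bibitem{Bougerol} P.~Bougerol. Comparaison des exposants de Lyapounov des processus markoviens multiplicatifs. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 24, 1988.

\bibitem{CLT} A.~Cao, B.~Lindner and P.~J. Thomas. A partial differential equation for the mean-return-time phase of planar stochastic oscillators. \emph{SIAM J. Appl. Math.} 80, 2020.

\bibitem{CE} D.~Chemnitz and M.~Engel. Positive Lyapunov exponent in the Hopf normal form with additive noise. \emph{Comm. Math. Phys.} 402, 2023.

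\bibitem{CGS} M.~Cranston, B.~Gess and M.~Scheutzow. Weak synchronization for isotropic flows. \emph{Discrete Contin. Dyn. Syst. Ser. B} 21, 2016.

\bibitem{DELR} T.~S. Doan, M.~Engel, J.~S.~W. Lamb and M.~Rasmussen. Hopf bifurcation with additive noise. \emph{Nonlinearity} 31, 2018.

\bibitem{DFG} R.~Douc, G.~Fort and A.~Guillin. Subgeometric rates of convergence of $f$-ergodic strong Markov processes. \emph{Stochastic Process. Appl.} 119, 2009.

\bibitem{ER} J.-P. Eckmann and D.~Ruelle. Ergodic theory of chaos and strange attractors. \emph{Rev. Modern Phys.} 57, 1985.

\bibitem{EK} M.~Engel and C.~Kuehn. A random dynamical systems perspective on isochronicity for stochastic oscillations. \emph{Comm. Math. Phys.} 386, 2021. arXiv:1911.08993.

\bibitem{FGS} F.~Flandoli, B.~Gess and M.~Scheutzow. Synchronization by noise. \emph{Probab. Theory Related Fields} 168, 2017.

\bibitem{Furstenberg} H.~Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.} 108, 1963.

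\bibitem{FK} H.~Furstenberg and Y.~Kifer. Random matrix products and measures on projective spaces. \emph{Israel J. Math.} 46, 1983.

\bibitem{Gordin} M.~I. Gordin. The central limit theorem for stationary processes. \emph{Dokl. Akad. Nauk SSSR} 188, 1969.

\bibitem{GHL} V.~P.~H. Goverse, A.~J. Homburg and J.~S.~W. Lamb. Intermittent two-point dynamics at the transition to chaos for random circle endomorphisms. arXiv:2503.08244, 2025.

\bibitem{GR} Y.~Guivarc'h and A.~Raugi. Fronti\`ere de Furstenberg, propri\'et\'es de contraction et th\'eor\`emes de convergence. \emph{Z. Wahrsch. Verw. Gebiete} 69, 1985.

\bibitem{Kifer} Y.~Kifer. \emph{Ergodic Theory of Random Transformations}. Birkh\"auser, 1986.

\bibitem{Kunita} H.~Kunita. \emph{Stochastic Flows and Stochastic Differential Equations}. Cambridge University Press, 1990.

\bibitem{Ledrappier} F.~Ledrappier. Positivity of the exponent for stationary sequences of matrices. In \emph{Lyapunov Exponents}, Lecture Notes in Math. 1186, Springer, 1986.

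\bibitem{LY} F.~Ledrappier and L.-S. Young. Entropy formula for random transformations. \emph{Probab. Theory Related Fields} 80, 1988.

\bibitem{LeJan} Y.~Le~Jan. \'Equilibre statistique pour les produits de diff\'eomorphismes al\'eatoires ind\'ependants. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 23, 1987.

\bibitem{Malicet} D.~Malicet. Random walks on $\mathrm{Homeo}(S^1)$. \emph{Comm. Math. Phys.} 356, 2017.

\bibitem{Newman} J.~Newman. Necessary and sufficient conditions for stable synchronization in random dynamical systems. \emph{Ergodic Theory Dynam. Systems} 38, 2018.

\bibitem{SP} J.~T.~C. Schwabedal and A.~Pikovsky. Phase description of stochastic oscillations. \emph{Phys. Rev. Lett.} 110, 2013.

\bibitem{Sussmann} H.~J. Sussmann. Orbits of families of vector fields and integrability of distributions. \emph{Trans. Amer. Math. Soc.} 180, 1973.

\bibitem{TL} P.~J. Thomas and B.~Lindner. Asymptotic phase for stochastic oscillators. \emph{Phys. Rev. Lett.} 113, 2014.

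\bibitem{Tyler} D.~E. Tyler. A distribution-free $M$-estimator of multivariate scatter. \emph{Ann. Statist.} 15, 1987.

\bibitem{Vorkastner} I.~Vorkastner. Noise dependent synchronization of a degenerate SDE. \emph{Stoch. Dyn.} 18, 2018.

\end{thebibliography}

\end{document}
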